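\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[totalwidth=14cm,totalheight=21cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^{2}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
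\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[Positive representations and Cayley components]{Every positive representation\\ lies in a Cayley component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\Theta$-positive representation of a closed surface group lies in a Cayley component of the character variety. With a theorem of Guichard, Labourie and Wienhard, this shows that positivity and Higgs bundles produce the same higher Teichm\"uller spaces, for every positive structure. The proof is uniform, and it settles the remaining cases, which are real forms of $F_4$, $E_6$, $E_7$ and $E_8$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $S$ be a closed oriented surface of genus at least $2$ and $G$ a simple real Lie group. A higher Teichm\"uller space is a union of components of the character variety of $\pi_1(S)$ in $G$ made of discrete and faithful representations. There are two general constructions. Guichard and Wienhard \cite{GW} classified the flag manifolds that carry a \emph{$\Theta$-positive structure}, and the representations that preserve a positive circle fill whole components \cite{GLW,BGLPW}. For the same list of groups, Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira \cite{BCGGO} used Higgs bundles to construct and parametrize the \emph{Cayley components}.

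The two constructions have been expected to agree since they appeared (see \cite[\S8]{BCGGO} and \cite{GLW}). Guichard, Labourie and Wienhard proved that Cayley components consist of positive representations \cite{GLW}. The converse is known for three of the four families of positive structures, each time for a different reason. For split groups it is the characterization of Hitchin components \cite{Hit} by Fock and Goncharov \cite{FG}; see also \cite{Lab,Gui}. For Hermitian groups of tube type it goes through the Toledo invariant \cite{BIW,BGR}. For $\mathrm{SO}(p,q)$ it follows from \cite{BP} and the classification of all components of the character variety \cite{ABCGGO}. The fourth family consists of the quaternionic real forms of $F_4$, $E_6$, $E_7$ and $E_8$, and to our knowledge the converse was open there. We prove it for all positive structures at once.

\medskip
\noindent{\bf Theorem \ref{thm:main}.} {\it A representation $\pi_1(S)\to G$ is $\Theta$-positive if and only if it is reductive and lies in a Cayley component associated with $(G,\Theta)$.}
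\medskip

In the exceptional cases this parametrizes the whole space of positive representations (Corollary \ref{cor:exceptional}).

The method comes from Tamburelli's work on constant mean curvature surfaces in $AdS_3$ \cite{Tam}. He reaches an arbitrary quasi-circle as a limit of curves for which the problem is already solved. He then obtains estimates and uniqueness from a maximum principle at infinity, recentring by isometries and using the compactness of uniform quasi-circles. His approximating curves are the equivariant ones. We reverse the roles: the equivariant curve is the target, and we approximate it by Lipschitz positive circles that need not be invariant under any surface group. These can be deformed linearly to a homogeneous circle, so no information on components of character varieties is needed. What we carry through the deformation and the limit is a pointwise structure on the harmonic extension of the curve, which we call a Cayley structure.

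\medskip
\noindent{\bf Theorem \ref{thm:structure}} (short form){\bf .} {\it The harmonic extension of a positive quasi-circle has a bounded Cayley structure that is invariant under all symmetries of the quasi-circle.}
\medskip

Two further ingredients adapt earlier work. The harmonic extensions are built with the stability method of Riestenberg and Smillie \cite{RS}, who treated positive quasi-circles for $\mathrm{PGL}_d(\R)$, following Benoist and Hulin \cite{BH}. The a priori estimate for Cayley structures extends the domination argument of Li \cite{Li} and Li and Mochizuki \cite{LM}. Compact families of quasi-circles are also central in \cite{LT}.

\subsection*{Outline of the paper}
Section \ref{sec:positive} recalls positive structures and defines Cayley structures. Section \ref{sec:circles} describes positive quasi-circles by cone-valued doubling measures and approximates them. Harmonic extensions are constructed in Section \ref{sec:harmonic}, and the a priori estimate is proved in Section \ref{sec:estimate}. Section \ref{sec:structure} combines these results, and Section \ref{sec:application} returns to representations.

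\section{Positive structures and Cayley structures}\label{sec:positive}

Let $\fg$ be a non-compact real Lie algebra with simple complexification $\fg^\CC$. Let $G^\CC$ be the adjoint group of $\fg^\CC$ and $G$ the subgroup preserving $\fg$. We write $gv$ for the adjoint action, and $Q^\circ$ for the identity component of a group $Q$. A point $x$ of the symmetric space $X$ of $G$ gives a Cartan involution $\theta_x$, extended complex linearly, and a Hermitian norm $|\cdot|_x$ on $\fg^\CC$. We identify $T_xX$ with the $(-1)$-eigenspace of $\theta_x$ in $\fg$. Fix $o\in X$, with stabilizer $K$, involution $\theta$ and decomposition $\fg=\fk\oplus\fs$. Fix a maximal abelian subspace $\fa\subset\fs$, identified with its dual, and a basis $\Delta$ of the restricted root system $\Sigma$.

\subsection*{Positive structures}
By \cite{GW}, the pairs $(\fg,\Theta)$, $\Theta\subset\Delta$, with a positive structure are the following:
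\begin{enumerate}
\item $\fg$ is split and $\Theta=\Delta$;
\item $\fg$ is Hermitian of tube type, so that $\Sigma=C_r$;
\item $\fg=\mathfrak{so}(p,q)$ with $2\le p<q$, so that $\Sigma=B_p$;
\item $\fg=\mathfrak f_{4(4)},\mathfrak e_{6(2)},\mathfrak e_{7(-5)}$ or $\mathfrak e_{8(-24)}$, so that $\Sigma=F_4$.
\end{enumerate}
In cases (2)--(4), $\Theta$ is the set of long simple roots. We fix one such pair.

Define $h\in\fa$ by $\alpha(h)=2$ for $\alpha\in\Theta$ and $\alpha(h)=0$ for $\alpha\in\Delta\setminus\Theta$. Let $\fg_j$ be the $2j$-eigenspace of $\ad h$, and put $\fl=\fg_0$, $\fu=\bigoplus_{j>0}\fg_j$, $\fu^-=\theta\fu$. The algebra $\fu$ is generated by $\fg_1=\bigoplus_{\alpha\in\Theta}\fu_\alpha$, where $\fu_\alpha$ is the $\fl$-module generated by the root space of $\alpha$. The parabolic subgroups $P=LU$ and $P^-=LU^-$ are the stabilizers of two transverse points $F_\infty$ and $F_0$ of $\cF=G/P$. Let $W_L$ be the Weyl group of $\Delta\setminus\Theta$. Let $\pi:U\to\fg_1$ be the homomorphism that sends $n$ to the $\fg_1$-component of $\log n$. We use the following results of \cite{GW,GLW}.

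\begin{itemize}
\item[(P1)] Each $\fu_\alpha$ contains an $L^\circ$-invariant open convex cone $\Omega_\alpha$ whose closure contains no line. The group $L^\circ$ is transitive on $\Omega=\sum_\alpha\Omega_\alpha$.
\item[(P2)] The sets $\exp\overline\Omega_\alpha$ generate a closed semigroup $U_{\ge0}$. It equals $\exp\overline\Omega_{\alpha_1}\cdots\exp\overline\Omega_{\alpha_N}$ for a fixed word $\alpha_1\cdots\alpha_N$. Its interior $U_{>0}$ is dense in it, and is a connected component of $\{n\in U: nF_0\text{ is transverse to }F_0\}$.
\item[(P3)] Call a tuple of at least three flags \emph{positive} if it is a $G$-translate of
\[
(F_\infty,F_0,n_1F_0,n_1n_2F_0,\dots),\qquad n_i\in U_{>0}.
\]
Cyclic permutations and subtuples of positive tuples are positive, and $G$ acts properly on positive triples.
\end{itemize}
By (P2), $U_{>0}U_{\ge0}\subset U_{>0}$, $\pi(U_{>0})=\Omega$ and $\exp\Omega\subset U_{\ge0}$.

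Let $\Pi=\Delta$ in case (1). In the other cases let $\Pi$ be the basis, contained in $\Sigma^+$, of the subsystem of long roots. This subsystem has type $A_1^r$, $D_p$ or $D_4$. Inspection gives:
\begin{itemize}
\item[(P4)] $\Pi$ is a basis of $\fa$, and each $\beta\in\Pi$ has multiplicity one and $\beta(h)=2$. The cone $\fa_\Pi=\{Y:\beta(Y)\ge0\text{ for all }\beta\in\Pi\}$ is the union of the $W_L$-translates of the closed Weyl chamber. In particular $\ad Y\ge0$ on $\fu$ for $Y\in\fa_\Pi$.
\end{itemize}
As in any root system, the elements of $\fa_\Pi$ are non-negative combinations of $\Pi$, with positive coefficients for interior points.

Each $\Omega_\alpha$ is the cone of a Euclidean Jordan algebra \cite{GW}. The roots in $\Pi$ give a Jordan frame, and the root spaces give the Peirce decomposition. A positive semidefinite element with a zero diagonal entry has a zero row \cite{FK}. In our notation:
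\begin{itemize}
\item[(P5)] There are root vectors $e_\beta$, $\beta\in\Pi$, such that $e=\sum e_\beta$ lies in $\Omega$, has stabilizer $K\cap L^\circ$ in $L^\circ$, and forms an $\mathfrak{sl}_2$-triple $\tau_0=(f,h,e)$ with $f=-\theta e=\sum f_\beta$. The $e_\beta$-coordinate is positive on $\Omega$. If it vanishes at $v\in\overline\Omega$, then $[T_\beta,v]=0$, where $(T_\beta)$ is the basis of $\fa$ dual to $\Pi$.
\end{itemize}
This is the $\Theta$-principal triple. It defines $\iota:\PSL_2(\CC)\to G^\CC$ and a totally geodesic map $u_0:\HH\to X$, $u_0(\gamma i)=\iota(\gamma)o$, where $\HH$ is the upper half-plane.

A \emph{positive circle} is a continuous map $\xi:\partial\HH=\R\cup\{\infty\}\to\cF$ that sends cyclically ordered tuples to positive tuples. Write $S=\Gamma\backslash\HH$. A representation $\rho:\Gamma\to G$ is \emph{$\Theta$-positive} if there is a $\rho$-equivariant positive circle.

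\subsection*{Cayley structures}
Let $Z\subset G^\CC$ be the centralizer of $\tau_0$. By (P5) its Lie algebra is $\fz=(\fk\cap\fl)^\CC$. We have $\ker\ad e=\fz\oplus V$ with $V\subset\fu^\CC$ and $\dim V=\dim(\fl\cap\fs)$. Choose a Cayley transform $\kappa\in\iota(\PSL_2(\CC))$, so that $\kappa h\in\fk^\CC$ and $\kappa f$ spans $du_0(T^{1,0}_i\HH)$. The involution $\sigma=\kappa^{-1}\theta\kappa$ fixes $h$ and $\fz$, and negates $e$ and $f$. Moreover
\[
\sigma=-1\quad\text{on }V.
\]
Indeed, all irreducible $\mathfrak{sl}_2$-summands of $\fg^\CC$ have odd dimension, so the trace of $\sigma$ on $\ker\ad e$ equals $\tr\sigma=\tr\theta=\dim\fz-\dim V$. In the terminology of \cite{BCGGO}, $\tau_0$ is the \emph{magical} triple of $(G,\Theta)$.

These properties determine $\sigma$, so $Z$ commutes with $\sigma$, and hence with $\theta$. Let $H\supset Z$ be the centralizer of $\sigma$ in $G^\CC$, and $\fm$ the $(-1)$-eigenspace of $\sigma$. The orbit $\cT=G^\CC\tau_0$ is closed in $(\fg^\CC)^3$, by rigidity of homomorphisms from $\mathfrak{sl}_2$. For $\tau=g\tau_0=(f_\tau,h_\tau,e_\tau)$ put $\sigma_\tau=g\sigma g^{-1}$ and $V_\tau=gV$. Define
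\[
\cY=\{(x,\varphi,\tau):\ x\in X,\ \tau\in\cT,\ \sigma_\tau=\theta_x,\ \varphi\in f_\tau+V_\tau\}.
\]
This is a closed subset of $T^\CC X\times\cT$. The group $G$ acts on it, and so does $\CC^*$, by $\lambda(x,\varphi,\tau)=(x,\lambda\varphi,(\lambda f_\tau,h_\tau,\lambda^{-1}e_\tau))$.

\begin{lemma}\label{lm:etale}
The projection $\cY\to T^\CC X$ is a local diffeomorphism with finite fibres, holomorphic over each point of $X$. The fibre over $(o,\kappa f)$ is a single point.
\end{lemma}

\begin{proof}
Over a point of $X$, the projection is isomorphic to the algebraic map $H\times_Z(f+V)\to\fm$. Let $\mathfrak h$ be the Lie algebra of $H$. By $\mathfrak{sl}_2$-theory, $\fm=[\mathfrak h,f]\oplus V$ and $\mathfrak h\cap\ker\ad f=\fz$. So the map is \'etale at $[1,f]$. It is equivariant under $H$ and under the maps $\varphi\mapsto t\,t^{h/2}\varphi$, which contract $f+V$ to $f$ as $t\to0$. Hence it is \'etale everywhere, and its fibres are finite.

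Suppose that $g(f+v)=f$ with $g\in H$ and $v\in V$. A Slodowy slice meets the orbit of $f$ only at $f$, so $v=0$. Then $g=z\exp\nu$ with $z\in Z$ and $\nu\in\ker\ad f\cap(\fu^-)^\CC$. Since $\sigma\nu=-\nu$ and $g,z$ commute with $\sigma$, we get $\nu=0$.
\end{proof}

We normalize lengths in $T^{1,0}\HH$ so that $y\partial_z$ is a unit vector, where $y=\operatorname{Im}z$.

\begin{defi}
A \emph{Cayley structure} on a harmonic map $u:\HH\to X$ is a continuous $\CC^*$-equivariant lift $\zeta\mapsto(u,du(\zeta),\tau(\zeta))$ to $\cY$ of the map $du:T^{1,0}\HH\setminus0\to T^\CC X$. It is \emph{bounded} if $\|\tau\|=\sup_{|\zeta|=1}|\tau(\zeta)|_u$ is finite.
\end{defi}

By Lemma \ref{lm:etale}, a Cayley structure is determined by its value at one vector, so a map has only finitely many. The map $u_0$ has exactly one, and it is bounded.

The canonical connection of $X$ pulls back to a unitary connection $\nabla$ on $\HH\times\fg^\CC$ that preserves the bracket and $\theta_u$. Harmonicity means that $\varphi=du(\partial_z)$ is holomorphic for $\nabla^{0,1}$, and Hitchin's equation reads
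\begin{equation}\label{eq:hitchin}
[\nabla_z,\nabla_{\bar z}]+\ad[\varphi,\varphi^*]=0 .
\end{equation}
Lemma \ref{lm:etale}, applied in a local holomorphic frame of the $H$-bundle, shows that $\tau(\partial_z)$ is holomorphic too.

\section{Positive quasi-circles}\label{sec:circles}

Here we give coordinates in which uniform quasi-circles form convex sets.

Call a positive circle \emph{normalized} if $\xi(\infty)=F_\infty$, $\xi(0)=F_0$ and $\xi(1)=nF_0$ with $n\in U_{>0}$ and $\pi(n)=e$. By (P1), every positive circle is $g\xi$ with $\xi$ normalized. The element $g$ is unique up to $Z\cap G$, which fixes $o$. So the \emph{centre} $c(g\xi)=go$ is well defined, and it is continuous by (P3). We use the topology of uniform convergence. By (P2), a normalized circle satisfies
\begin{equation}\label{eq:chart}
\xi(t)=n(t)F_0,\qquad n(s)^{-1}n(t)\in U_{>0}\quad\text{for real }s<t .
\end{equation}

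\begin{defi}
A \emph{uniform family} is a $G\times\PSL_2(\R)$-invariant set of positive circles whose normalized members form a compact set. A \emph{positive quasi-circle} is a member of a uniform family.
\end{defi}

For $v,v'\in\fg_1$ write $v\le v'$ if $v'-v\in\overline\Omega$. For $a:\R\to\fg_1$ and $I=[s,t]$ with $s<t$, write $a(I)=a(t)-a(s)$. Given $M\ge1$, let $\cA_M$ be the set of continuous maps $a$ such that $a(0)=0$, $a(1)=e$, every $a(I)$ lies in $\Omega$, and
\[
a(I)\le M\,a(J)\quad\text{for all adjacent intervals $I,J$ of equal length.}
\]
For $\mathrm{PGL}_d(\R)$, these coordinates underlie the cross-ratios of \cite{RS}. The set $\cA_M$ is convex. If $J$ is one half of $I$, then
\begin{equation}\label{eq:halves}
\tfrac1{M+1}\,a(I)\le a(J)\le\tfrac M{M+1}\,a(I).
\end{equation}
This gives local equicontinuity and a lower bound for each $a(I)$. Hence $\cA_M$ is compact for locally uniform convergence.

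Each $a\in\cA_M$ has locally bounded variation, uniformly in $a$. Let $n_a:\R\to U$ solve $dn=n\,da$ with $n(0)=1$. It is a finite sum of iterated Stieltjes integrals, so it depends continuously on $a$. We have $\pi\circ n_a=a$. For $s<t$, the element $n_a(s)^{-1}n_a(t)$ is the limit of the products $\prod_k\exp a(I_k)$ over finer and finer partitions of $[s,t]$, so it lies in $U_{\ge0}$. Put $\xi_a(t)=n_a(t)F_0$ and $\xi_a(\infty)=F_\infty$.

\begin{prop}\label{prop:circles}
\emph{(i)} For $a\in\cA_M$, the map $\xi_a$ is a normalized positive circle that depends continuously on $a$. All these circles lie in one uniform family $\cK_M$.

\emph{(ii)} For every uniform family there is $M$ such that each normalized member is $\xi_a$ for some $a\in\cA_M$.
\end{prop}

The main point is strict positivity. It comes from the following lemma.

\begin{lemma}\label{lm:orbit}
Let $B$ be a minimal parabolic subgroup of $G$ whose orbit $O=BF_0$ is not open. There is a neighbourhood $\mathcal N$ of $F_0$ such that, if $n\in U_{\ge0}$ and $nF_0\in O\cap\mathcal N$, then $\pi(n)\notin\Omega$.
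\end{lemma}

\begin{proof}
The group $B\cap P^-$ contains a maximal split torus. So there is $p\in(P^-)^\circ$ such that $B'=pBp^{-1}$ contains $\exp\fa$. Choose a path $p_t$ in $P^-$ from $1$ to $p$. Let $\mathcal N$ be the open set of flags $F$ such that $p_tF$ is transverse to $F_\infty$ for all $t$. If $F\in\mathcal N\cap U_{>0}F_0$, then $p_tF$ stays transverse to both $F_0$ and $F_\infty$, so $pF\in U_{>0}F_0$ by (P2). By density, for $n$ as in the statement,
\[
pnF_0=n'F_0\quad\text{with }n'\in U_{\ge0}.
\]
This flag lies in the Bruhat cell $B'F_0=(B'\cap U)F_0$, so $n'\in B'\cap U$.

If every $\beta\in\Pi$ were a root of $B'$, then (P4) would give $U\subset B'$ and $O$ would be open. So some $\beta\in\Pi$ is not a root of $B'$, and the $e_\beta$-coordinate of $\pi(n')$ vanishes. Write $n'=\prod\exp v_i$ with $v_i\in\overline\Omega$. Then $\pi(n')=\sum v_i$, and (P5) shows that each $v_i$ commutes with $T_\beta$.

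Let $Q$ be the parabolic subgroup given by the non-positive eigenspaces of $\ad T_\beta$. It contains $n'$, and it contains $U^-$ by (P4). We have $pn=n'p'$ with $p'\in P^-$. If $l\in L^\circ$ and $l'\in L$ are the Levi components of $p$ and $p'$, it follows that $(lnl^{-1})(ll'^{-1})\in Q$. Conjugating by $\exp(-th)\in Q$ and letting $t\to+\infty$ gives $ll'^{-1}\in Q$. Hence $lnl^{-1}\in Q\cap U$. As $\ad T_\beta\ge0$ on $\fu$, this element centralizes $T_\beta$. So the $e_\beta$-coordinate of $l\pi(n)$ vanishes, and $\pi(n)\notin\Omega$.
\end{proof}

\begin{cor}\label{cor:generic}
Let $a\in\cA_M$. For each minimal parabolic subgroup $B$, the flag $\xi_a(t)$ lies in the open $B$-orbit for all but countably many $t$. Moreover $n_a(s)^{-1}n_a(t)\in U_{>0}$ for $s<t$.
\end{cor}

\begin{proof}
Let $O$ be one of the finitely many non-open orbits. If $\xi_a(t)\in O$, then Lemma \ref{lm:orbit}, translated by $n_a(t)$, gives $\xi_a(t')\notin O$ for all $t'>t$ close to $t$. Hence $\xi_a^{-1}(O)$ is countable.

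Now take $B$ fixing $\xi_a(s)$. Its open orbit consists of the flags transverse to $\xi_a(s)$, and it contains $\xi_a(t')$ for some $t'\in(s,t)$. By (P2), $n_a(s)^{-1}n_a(t')\in U_{>0}$. We conclude with $U_{>0}U_{\ge0}\subset U_{>0}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circles}]
(i) Positivity follows from Corollary \ref{cor:generic} and (P3). To study continuity at $\infty$, let $A(t)=t_0+rt$ with $r>0$. Choose $l\in L^\circ$ with $le=a([t_0,t_0+r])$. Then
\begin{equation}\label{eq:recentre}
\xi_a\circ A=n_a(t_0)\,l\,\xi_b,\qquad b=l^{-1}(a\circ A-a(t_0))\in\cA_M .
\end{equation}
Take $t_0=0$ and $r\ge1$, and write $l=l_r$. By \eqref{eq:halves} there are $C,\epsilon>0$, depending only on $M$, with $l_r^{-1}e\le Cr^{-\epsilon}e$. Since $l_r^{-1}$ preserves the order on $\fg_1$, and $\fg_1$ generates $\fu$, after enlarging $C$ we have
\begin{equation}\label{eq:contraction}
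\|l_r^{-1}|_{\fu}\|=\|l_r|_{\fu^-}\|\le Cr^{-\epsilon}.
\end{equation}
The flags $\xi_b(\pm1)$, $b\in\cA_M$, are transverse to $F_0$, so they form a compact subset of $U^-F_\infty$. Hence $\xi_a(\pm r)=l_r\xi_b(\pm1)\to F_\infty$ as $r\to\infty$, uniformly in $a$. This proves the continuity statements.

Let $\cK_M=\{g\,\xi_a\circ k: g\in G,\ a\in\cA_M,\ k\in\mathrm{PSO}(2)\}$. This set is $\PSL_2(\R)$-invariant by \eqref{eq:recentre} and the Iwasawa decomposition. Its normalized members form a compact set by (P3).

(ii) Write a normalized member as in \eqref{eq:chart}, and put $a=\pi\circ n$. By compactness, $M^{-1}e\le a([-1,0])\le Me$ for a uniform $M$. Invariance of the family under affine maps gives $a\in\cA_M$. If $n=\prod\exp v_i\in U_{\ge0}$ as in (P2), then $0\le v_i\le\pi(n)$, so $\log n=\pi(n)+O(|\pi(n)|^2)$ when $\pi(n)$ is small. Apply this to the increments of $n(t)$ over fine partitions. As $a$ is continuous with locally bounded variation, we obtain $n(t)=n_a(t)$.
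\end{proof}

Call $a$ \emph{regular} if there is $\lambda\ge1$ with $\lambda^{-1}|I|e\le a(I)\le\lambda|I|e$ for all intervals $I$.

\begin{lemma}\label{lm:approx}
For every $M$ there is $M'\ge M$ such that each $a\in\cA_M$ is a limit of regular elements of $\cA_{M'}$.
\end{lemma}

\begin{proof}
Restrict the $\overline\Omega$-valued measure $da$ to $[-j,j]$, and extend it to a periodic measure $m_j$ by repeated reflection. Let $I,J$ be adjacent intervals of length $r$. Suppose first that $r\le j$. Folding onto $[-j,j]$ maps $I\cup J$ into an interval $I'$ of length $2r$. It is at most two-to-one on $I$, and the image of $J$ has length at least $r/2$. So \eqref{eq:halves} gives $m_j(I)\le2a(I')\le M'm_j(J)$, with $M'$ depending only on $M$. If $r>j$, cut $I$ and $J$ into equal pieces of length between $j/2$ and $j$. The measure of each piece is uniformly comparable to $a([-j,j])$, and the same inequality follows after enlarging $M'$.

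Now average the translates of $m_j$ over $[-1/j,1/j]$. This preserves the doubling inequality and gives a continuous periodic density with values in $\Omega$. The primitives vanishing at $0$ converge to $a$. We normalize them by elements of $L^\circ$ tending to $1$.
\end{proof}

\section{Existence of harmonic extensions}\label{sec:harmonic}

We first extend a positive circle $\xi$ in an elementary way. Fix a non-zero smooth function $\chi\ge0$ on $\HH$ with compact support. Let $w_\xi(z)\in X$ be the minimum point of
\[
x\longmapsto\int_{\PSL_2(\R)}\chi(\gamma^{-1}z)\,d\big(x,c(\xi\circ\gamma)\big)^2\,d\gamma .
\]
By the implicit function theorem, $w_\xi$ is smooth and depends continuously on $\xi$ in $C^2_{loc}$. Also $w_{g\xi\circ\gamma}=g\,w_\xi\circ\gamma$. Hence the first two covariant derivatives of $w_\xi$ are bounded uniformly on each uniform family.

\begin{teo}\label{thm:harmonic}
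Let $\cK$ be a uniform family. For each $\xi\in\cK$ there is a unique harmonic map $u_\xi:\HH\to X$ at bounded distance from $w_\xi$. These maps are uniformly Lipschitz, depend continuously on $\xi$ in $C^\infty_{loc}$, and satisfy $u_{g\xi\circ\gamma}=g\,u_\xi\circ\gamma$.
\end{teo}

We follow the strategy of \cite{BH,RS}. The next lemma is a form of the stability condition of \cite{RS}. We write $b_\eta$ for a Busemann function of $\eta\in\partial_\infty X$.

\begin{lemma}\label{lm:drift}
For $\xi\in\cK$ and $\eta\in\partial_\infty X$, the mean of $b_\eta\circ w_\xi$ over the circle of radius $R$ about $i$ tends to $+\infty$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The function is Lipschitz. By Fatou's lemma, it suffices to show that it grows at least linearly along almost every ray from $i$. Choose a minimal parabolic subgroup $B$ fixing $\eta$. By Proposition \ref{prop:circles} and Corollary \ref{cor:generic}, we need only consider rays whose endpoint is mapped by $\xi$ into the open $B$-orbit. After a rotation and an element of $G$, the ray is $\{ir:r\ge1\}$ and $\xi=\xi_a$. By \eqref{eq:recentre}, $w_\xi(ir)$ stays at bounded distance from $l_ro$.

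The point of $\cF$ fixed by $B$ is transverse to $F_\infty$. Hence $\eta=nk\eta'$, where $n\in U$, $k\in K\cap L^\circ$, and $\eta'$ is the endpoint of the ray $\exp(-tT)o$ for a unit vector $T$ in the closed Weyl chamber. Write $k^{-1}l_ro=\exp(Y_r)o$ with $Y_r\in\fl\cap\fs$. By \eqref{eq:contraction}, $d(n^{-1}l_ro,l_ro)\to0$, and the symmetric operator $\ad Y_r$ is at least $\epsilon\log r-C$ on $\fu$. Convexity of $b_{\eta'}$ gives
\[
b_\eta(w_\xi(ir))\ge\langle T,Y_r\rangle-C'.
\]
Now $T$ is a non-zero non-negative combination of the roots $\beta\in\Pi$, and
\[
\langle\beta,Y_r\rangle=\langle[Y_r,e_\beta],e_\beta\rangle/|e_\beta|^2\ge\epsilon\log r-C .
\]
Since $d(i,ir)=\log r$, the growth is at least linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
We use standard facts on harmonic maps to non-positively curved targets \cite{SY}. We also use Cheng's estimate \cite{Cheng}, which bounds $|du|$ at the centre of a unit disc in terms of the diameter of the image.

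\emph{Existence.} Let $u$ be the harmonic map on a geodesic disc $D$ with the same boundary values as $w_\xi$. Then $\Delta d(u,w_\xi)\ge-C$ weakly, with $C$ depending only on $\cK$. The distance to the centre of $D$ has Laplacian at least $1$. So the maximum principle gives
\begin{equation}\label{eq:boundary}
d(u(z),w_\xi(z))\le C\,d(z,\partial D).
\end{equation}

We claim that $\max d(u,w_\xi)$ is bounded independently of $D$ and $\xi$. Otherwise there are $\xi_j,D_j,u_j$ whose maxima $d_j$ tend to infinity. Recentre so that the maximum is attained at $i$ and $\xi_j$ is normalized. By \eqref{eq:boundary}, the discs $D_j$ exhaust $\HH$. Passing to a subsequence, $\xi_j\to\xi\in\cK$ and $u_j(i)\to\eta\in\partial_\infty X$. Put $x_j=w_{\xi_j}(i)$, and fix $R>0$.

On the disc of radius $R+2$ about $i$, the function $d(u_j,x_j)^2$ is at most $(d_j+O(1))^2$. It equals $d_j^2$ at the centre, and its Laplacian is at least $2|du_j|^2$. By Green's formula, the energy of $u_j$ on the disc of radius $R+1$ is $O(d_j)$. Bochner's inequality $\Delta|du_j|^2\ge-2|du_j|^2$ and the mean value inequality give $|du_j|=O(\sqrt{d_j})$ on the disc of radius $R$. Hence $u_j\to\eta$ uniformly on that disc, and there
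\[
d(u_j(z),w_{\xi_j}(z))-d(u_j(z),x_j)\longrightarrow b_\eta(w_\xi(z))-b_\eta(w_\xi(i))
\]
uniformly. The first term on the left is at most $d_j$. The second is subharmonic with value $d_j$ at $i$. So the right side has non-positive mean over the circle of radius $R$. As $R$ is arbitrary, this contradicts Lemma \ref{lm:drift} and proves the claim.

Letting $D$ exhaust $\HH$, we obtain $u_\xi$, with uniform bounds on $d(u_\xi,w_\xi)$ and $|du_\xi|$.

\emph{Uniqueness.} Suppose that $u,u'$ are two solutions with $\sup d(u,u')>0$. Recentre along a maximizing sequence and pass to a limit. We get two solutions, still called $u,u'$, for another member of $\cK$, and now the supremum is attained. The subharmonic function $d(u,u')$ is then a positive constant.

Write $u'=\exp_u\nu$. The equality case in the second variation formula gives $\nabla\nu=0$ and $[\nu,du]=0$. So $\nu$ is constant as a map to $\fg$. Hence $u$ takes values in the parallel set $\{x:\theta_x\nu=-\nu\}$ of a geodesic. If $\eta_\pm$ are its endpoints, then $b_{\eta_+}+b_{\eta_-}$ is constant on this set. This again contradicts Lemma \ref{lm:drift}.

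Equivariance and continuity follow from uniqueness, the uniform bounds and elliptic regularity.
\end{proof}

For $a^0(t)=te$, the circle $\xi_{a^0}(t)=\exp(te)F_0$ is $\iota$-equivariant. Its harmonic extension is therefore $u_0$.

\section{Study of bounded Cayley structures}\label{sec:estimate}

The following estimate allows Cayley structures to pass to limits.

\begin{prop}\label{prop:estimate}
For each $\Lambda$ there is $D$ with the following property. If $u:\HH\to X$ is harmonic with $|du|\le\Lambda$, and $\tau$ is a bounded Cayley structure on $u$, then $\|\tau\|\le D$.
\end{prop}

We will apply the maximum principle at infinity to one holomorphic section for each simple root. For $\delta\in\Delta$, let $\mathfrak n_\delta$ be the nilradical of the corresponding maximal parabolic subalgebra, of dimension $d$. Let $W_\delta\subset\bigwedge^d\fg$ be the $\fg$-module generated by $\bigwedge^d\mathfrak n_\delta$. Its highest weight is a positive multiple of the fundamental weight $\omega_\delta$. Choose an orthonormal basis $(x_k)$ of $\fa$-weight vectors of the top eigenspace of $h$ in $W_\delta$, and put
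\[
v_\delta=\sum_k x_k\otimes x_k\in(W_\delta\otimes W_\delta)^\CC .
\]
This vector is killed by $\fu$ and by $\fk\cap\fl$, so it is fixed by $U^\CC$ and $Z^\circ$. It satisfies $hv_\delta=2\mu_\delta v_\delta$ with $\mu_\delta\ge1$.

\begin{lemma}\label{lm:algebra}
Let $(x,\varphi,\tau)\in\cY$ with $\tau=g\tau_0$. Put $s_\delta=gv_\delta$ and $R=\max_\delta|s_\delta|^{1/\mu_\delta}$, where norms and adjoints are taken at $x$.
\begin{enumerate}
\item[(i)] $|\varphi^*s_\delta|^2-|\varphi s_\delta|^2\ge-CR^{2\mu_\delta-2}$, with $C$ depending only on $(\fg,\Theta)$.
\item[(ii)] Upper bounds on $R$ and $|\varphi|$ give an upper bound on $|\tau|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $x=o$. The compact form of $G^\CC$ is transitive on $G^\CC/P^\CC$. Combine this with the polar decomposition \cite{FJ} of the symmetric pair $(L^\CC,Z^\circ)$, whose involution is $\theta$. We get
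\[
g=k\exp(Y)\,z\,n,\qquad k\text{ unitary},\ Y\in\fa,\ z\in Z^\circ,\ n\in U^\CC .
\]
As $W_L$ is represented in $K\cap L^\circ\subset Z^\circ$, we may assume that $\alpha(Y)\ge0$ for $\alpha\in\Delta\setminus\Theta$. Put $s=k^{-1}s_\delta=\exp(Y)v_\delta$. Since $\varphi\in g(f+V)$,
\[
k^{-1}\varphi=\varphi_{-1}+\varphi_0+\varphi_+,\qquad\varphi_{-1}=\exp(Y)f,\quad\varphi_0\in\fl^\CC,\quad\varphi_+\in\fu^\CC .
\]

(i) We first show that $\varphi_0$ does not contribute. The involution $\sigma'=k^{-1}\theta k$ is unitary, commutes with taking adjoints and negates $k^{-1}\varphi$. It is the conjugate of $\sigma$ by $\exp(Y)zn\in P^\CC$. So it preserves the filtration by the spaces $\bigoplus_{i\ge j}\fg_i^\CC$ and, being unitary, the grading. On $\fl^\CC$ it equals $\exp(Y)\sigma\exp(-Y)$. Therefore $\exp(-Y)\varphi_0$ and $\exp(-Y)\varphi_0^*$ lie in $\fl^\CC\cap\fm$. This space is Killing-orthogonal to $\fz$, so it is contained in $(\fl\cap\fs)^\CC$. The bracket of the two elements thus lies in $\fz$. Hence $[\varphi_0,\varphi_0^*]s=0$, and $|\varphi_0^*s|=|\varphi_0s|$.

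We have $\varphi_+s=0$, and the eigenspaces of $h$ are orthogonal. Hence
\begin{equation}\label{eq:graded}
|\varphi^*s_\delta|^2-|\varphi s_\delta|^2\ge-|\varphi_{-1}s|^2=-|\exp(Y)(fv_\delta)|^2 .
\end{equation}

Put $Y'=Y-\frac12(\log R)h$. Each $v_\delta$ has a component of norm one whose weight is a positive multiple of $\omega_\delta$. So the definition of $R$ gives $\omega_\delta(Y')\le0$ for all $\delta$. By (P4), each $\nu\in\fa_\Pi$ is a $W_L$-translate of a dominant $\nu^+$. Since $\alpha(Y')\ge0$ for $\alpha\in\Delta\setminus\Theta$, we have $\nu(Y')\le\nu^+(Y')\le0$. That is,
\begin{equation}\label{eq:weights}
\nu(Y)\le\tfrac12\nu(h)\log R\qquad\text{for }\nu\in\fa_\Pi .
\end{equation}

The weights occurring in $fv_\delta$ have the form $\nu=2\lambda-\beta$, where $\lambda$ is the weight of some $x_k$, $\beta\in\Pi$ and $f_\beta x_k\ne0$. As $\fu$ kills $x_k$, $\mathfrak{sl}_2$-theory gives $\lambda\in\fa_\Pi$ and $\langle\lambda,\beta^\vee\rangle\ge1$. Distinct elements of $\Pi$ have non-positive inner product, so $\nu\in\fa_\Pi$. Also $\nu(h)=2\mu_\delta-2$. Now \eqref{eq:graded} and \eqref{eq:weights} give (i).

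(ii) We have $|\varphi_{-1}|\le|\varphi|$, so $\beta(Y)$ is bounded below for all $\beta\in\Pi$. Inequality \eqref{eq:weights}, for one $\nu$ in the interior of $\fa_\Pi$, bounds a positive combination of the $\beta(Y)$ from above. Hence $Y$ is bounded.

Put $n'=znz^{-1}$. Then $\exp(-Y)k^{-1}\varphi=n'(f+v)$ for some $v\in V$, and this element is bounded. The action map $U^\CC\times(f+\ker\ad e)\to f+(\fl\oplus\fu)^\CC$ is an isomorphism of varieties \cite[Lemma 2.1]{GG}. So $n'$ is bounded, and so is $\tau=k\exp(Y)n'\tau_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
As $\HH$ is simply connected, $\tau(\partial_z)$ lifts to a map $z\mapsto g(z)Z^\circ\in G^\CC/Z^\circ$. Then $s_\delta=g(z)v_\delta$ is a nowhere vanishing holomorphic section. For $\varphi=du(\partial_z)$, equation \eqref{eq:hitchin} gives
\[
\partial_z\partial_{\bar z}\log|s_\delta|^2\ge\frac{|\varphi^*s_\delta|^2-|\varphi s_\delta|^2}{|s_\delta|^2}.
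\]
We have $\tau(y\partial_z)=g\,y^{-h/2}\tau_0$ and $g\,y^{-h/2}v_\delta=y^{-\mu_\delta}s_\delta$. The functions
\[
\psi_\delta=\mu_\delta^{-1}\log|s_\delta|-\log y
\]
are therefore bounded, because $\tau$ is bounded, $\cT$ is closed and $Z/Z^\circ$ is finite. Let $m=\max_\delta\sup\psi_\delta$, and choose $\delta$ with $\sup\psi_\delta=m$.

The hyperbolic Laplacian is $4y^2\partial_z\partial_{\bar z}$, and $\Delta(-\log y)=1$. Lemma \ref{lm:algebra}(i), applied at the vector $y\partial_z$, gives
\[
\Delta\psi_\delta\ge1-2C\exp\big((2\mu_\delta-2)m-2\mu_\delta\psi_\delta\big).
\]
By the Omori--Yau maximum principle \cite{Yau}, there are points $z_j$ with $\psi_\delta(z_j)\to m$ and $\limsup\Delta\psi_\delta(z_j)\le0$. Hence $\exp(2m)\le2C$. This bounds $R$ at every point by a constant depending only on $(\fg,\Theta)$, and Lemma \ref{lm:algebra}(ii) concludes the proof.
\end{proof}

\section{Existence of a Cayley structure}\label{sec:structure}

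We can now transport the Cayley structure of $u_0$ to every quasi-circle.

\begin{teo}\label{thm:structure}
Let $\cK$ be a uniform family. One can assign to each $\xi\in\cK$ a bounded Cayley structure $\tau_\xi$ on $u_\xi$ in such a way that
\[
\tau_{g\xi\circ\gamma}=g\,\tau_\xi\circ d\gamma\qquad\text{for all }g\in G,\ \gamma\in\PSL_2(\R).
\]
\end{teo}

\begin{proof}
Take $M$ from Proposition \ref{prop:circles}(ii) and $M'$ from Lemma \ref{lm:approx}. Let $\cR$ be the convex set of regular elements of $\cA_{M'}$. It contains $a^0$, and its closure contains $\cA_M$. Write $u_a=u_{\xi_a}$. By Theorem \ref{thm:harmonic} for $\cK_{M'}$ and Proposition \ref{prop:estimate}, there is $D$ such that $\|\tau\|\le D$ for every bounded Cayley structure on every $u_a$, $a\in\cA_{M'}$.

We use two consequences of Lemma \ref{lm:etale}.
\begin{itemize}
\item[(a)] Suppose that connected sets lie in a fixed compact subset of $\cY$, and that their projections converge to one point of $T^\CC X$. Then their diameters tend to $0$. Indeed, they accumulate only on a finite fibre.
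\item[(b)] Suppose that $a_j\to a$ in $\cA_{M'}$, and that $\tau_j$ is a bounded Cayley structure on $u_{a_j}$. Then a subsequence converges locally uniformly to a bounded Cayley structure on $u_a$. Indeed, since $\|\tau_j\|\le D$, the lifts stay locally in a compact subset of $\cY$. Their derivatives are then locally bounded, because $u_{a_j}\to u_a$ in $C^2_{loc}$.
\end{itemize}

\emph{Step 1: for $a\in\cR$, the map $u_a$ has exactly one bounded Cayley structure.}
Put $a^s=(1-s)a^0+sa$ for $s\in[0,1]$. If $\lambda$ is a regularity constant of $a$, then for all intervals $I$,
\begin{equation}\label{eq:uniform}
\pm\big(a^s(I)-a^{s'}(I)\big)\le\lambda^2|s-s'|\,a^{s'}(I).
\end{equation}
For a unit vector $\zeta$, consider the path $s\mapsto du_{a^s}(\zeta)$ in $T^\CC X$. A lift of this path to $\cY$ can be continued as long as $|\tau|$ stays bounded. We claim that there is $\epsilon>0$, independent of $\zeta$ and $s_0$, such that a lift with $|\tau|\le D$ at time $s_0$ exists and satisfies $|\tau|<D+1$ for $|s-s_0|\le\epsilon$.

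Otherwise there are unit vectors $\zeta_j$, intervals $J_j\subset[0,1]$ of length tending to $0$, and lifts over $J_j$ along which $|\tau|\le D+1$ and $|\tau|$ passes from at most $D$ to $D+1$. By rotation equivariance we may take $\zeta_j=dA_j(\zeta_0)$, where $A_j$ is affine and $\zeta_0=\partial_z\in T^{1,0}_i\HH$. Recentre using \eqref{eq:recentre}:
\[
\xi_{a^s}\circ A_j=g_j(s)\,\xi_{b_j(s)},\qquad g_j(s)\in G,\quad b_j(s)\in\cA_{M'} .
\]
Choose the normalizing element of $L^\circ$ at one time $s_j\in J_j$, and correct it at other times using a continuous local section of $L^\circ\to\Omega$ at $e$. This is possible by \eqref{eq:uniform}. It makes $g_j$ continuous, and $b_j(s)-b_j(s_j)$ tends to $0$ locally uniformly on $\R$, uniformly in $s\in J_j$. After passing to a subsequence, $b_j(s)\to b\in\cA_{M'}$ uniformly in $s$. Then
\[
g_j(s)^{-1}du_{a^s}(\zeta_j)=du_{b_j(s)}(\zeta_0)\longrightarrow du_b(\zeta_0)
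\]
uniformly in $s\in J_j$. By (a), the lifts translated by $g_j(s)^{-1}$ have diameter tending to $0$. But the $G$-invariant function $|\tau|$ varies by at least $1$ along each of them. This proves the claim.

Now start with a bounded Cayley structure at time $s_0$ and lift all these paths. As $\cY\to T^\CC X$ is an equivariant local diffeomorphism, the lifts are continuous and equivariant in $\zeta$. They give bounded Cayley structures for $|s-s_0|\le\epsilon$. These satisfy $\|\tau\|\le D$ again, so we can repeat the process until $[0,1]$ is covered. This works in both directions, and gives a bijection between the bounded Cayley structures of $u_0$ and those of $u_a$. So $u_a$ has exactly one, which we call $\tau_a$. By (b), it depends continuously on $a\in\cR$.

\emph{Step 2: passage to the limit.}
Let $a\in\cA_M$ and let $a_j\to a$ with $a_j\in\cR$. By (b), a subsequence of $\tau_{a_j}$ converges to a bounded Cayley structure on $u_a$. Let $a_j'\to a$ be another sequence in $\cR$. The segments $[a_j,a_j']$ lie in $\cR$ and converge to $a$. The values at $\zeta_0$ of the lifts $\tau_b$, $b\in[a_j,a_j']$, form connected sets to which (a) applies. So all limits agree at $\zeta_0$, and hence everywhere. This defines $\tau_a$ for $a\in\cA_M$. A diagonal argument shows that it is continuous in $a$.

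\emph{Step 3: equivariance.}
For $\xi=g\xi_a\in\cK$ with $a\in\cA_M$, put $\tau_\xi=g\tau_a$. To see that this is well defined, suppose that $g\xi_a=\xi_{a'}$. Then $g\in L$ fixes $e$ and preserves $U_{>0}$, by (P2). So $g$ preserves $\Omega$ and $\cR$, and $a'=ga$. The equality $g\tau_a=\tau_{ga}$ holds on $\cR$ by uniqueness, and passes to the limit.

The assignment $\xi\mapsto\tau_\xi$ is $G$-equivariant, and it is continuous by (P3). Fix $\xi$. For $\gamma\in\PSL_2(\R)$, the map $\tau_{\xi\circ\gamma}\circ d\gamma^{-1}$ is a Cayley structure on $u_\xi$ that depends continuously on $\gamma$. There are finitely many such structures and $\PSL_2(\R)$ is connected. So it equals $\tau_\xi$ for all $\gamma$.
\end{proof}

\section{Application to positive representations}\label{sec:application}

Fix a complex structure $S=\Gamma\backslash\HH$, with canonical bundle $K_S$. The group $H$ is conjugate by $\kappa$ to $K^\CC$. A $G$-Higgs bundle is a holomorphic $H$-bundle $E$ together with a holomorphic section of $E[\fm]\otimes K_S$. The non-abelian Hodge correspondence identifies the moduli space $\mathcal M(G)$ of polystable $G$-Higgs bundles with the space of conjugacy classes of reductive representations $\Gamma\to G$.

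Let $T=\exp(\CC h)\cong\CC^*$ and $V_j=V\cap\fg_j^\CC$. A Higgs bundle has \emph{Slodowy form} if $E$ is induced from a $Z\times T$-bundle whose $T$-factor identifies $E[\CC f]$ with $K_S^{-1}$, and the Higgs field is
\[
f+\sum_j\phi_j,\qquad\phi_j\in H^0\big(E_Z[V_j]\otimes K_S^{j+1}\big).
\]
By \cite{BCGGO}, the data $(E_Z,\phi_j)$ amount to a list of holomorphic differentials and a twisted Higgs bundle, the \emph{Cayley partner}, for a real group $\widetilde G$ whose maximal compact subgroup has complexification $Z$.

\begin{teo}[\cite{BCGGO,GLW}]\label{thm:known}
There are integers $m$ and $l_j$, depending on $(\fg,\Theta)$, such that the Slodowy form defines a continuous, injective, open and closed map
\[
\Psi:\mathcal M_{K_S^{m+1}}(\widetilde G)\times\bigoplus_jH^0(K_S^{l_j+1})\longrightarrow\mathcal M(G).
\]
The representations in its image are $\Theta$-positive.
\end{teo}

The components of the image of $\Psi$ are the \emph{Cayley components} associated with $(G,\Theta)$.

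\begin{teo}\label{thm:main}
A representation $\rho:\pi_1(S)\to G$ is $\Theta$-positive if and only if it is reductive and lies in a Cayley component associated with $(G,\Theta)$.
\end{teo}

\begin{proof}
One implication is part of Theorem \ref{thm:known}. For the other, let $\xi$ be a $\rho$-equivariant positive circle. Since $\Gamma\backslash\PSL_2(\R)$ is compact, (P3) shows that the $G\times\PSL_2(\R)$-orbit of $\xi$ is a uniform family. By Theorems \ref{thm:harmonic} and \ref{thm:structure}, the map $u=u_\xi$ and the structure $\tau=\tau_\xi$ are $\rho$-equivariant. In particular $\rho$ has an equivariant harmonic map, so it is reductive \cite{Cor}. Its Higgs bundle is polystable and is given by
\[
E=\Gamma\backslash\{(z,g)\in\HH\times G^\CC: g\sigma g^{-1}=\theta_{u(z)}\},
\]
with Higgs field the $(1,0)$-part of $du$.

Consider the frames $g$ such that $g\tau_0=\tau(\zeta)$ for some non-zero $\zeta\in T_z^{1,0}\HH$. As $\tau$ is holomorphic and equivariant, they form a holomorphic reduction of $E$ to $Z\times T$. The map $\zeta\mapsto f_{\tau(\zeta)}$ identifies $K_S^{-1}$ with $E[\CC f]$. Since $du(\zeta)\in f_{\tau(\zeta)}+V_{\tau(\zeta)}$, the Higgs bundle has Slodowy form.

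It remains to consider the stability of the Cayley partner. Take a parabolic reduction of $E_Z$, defined by an element $s\in i(\fk\cap\fl)$, that is compatible with the Higgs field of the partner. The element $s$ commutes with $\tau_0$ and is Killing-orthogonal to $h$. So the induced reduction of $E$ is compatible with its Higgs field and has the same degree, when both degrees are computed with the Killing form of $\fg$. Hence the partner is semistable. Degenerating it to its polystable representative does not change the corresponding point of $\mathcal M(G)$. Thus $\rho$ lies in the image of $\Psi$.
\end{proof}

In case (4), the data in Theorem \ref{thm:known} are $m=3$ and $(l_1,l_2)=(1,5)$ \cite{BCGGO}. We obtain the following parametrization.

\begin{cor}\label{cor:exceptional}
Let $\fg$ be $\mathfrak f_{4(4)}$, $\mathfrak e_{6(2)}$, $\mathfrak e_{7(-5)}$ or $\mathfrak e_{8(-24)}$, and let $\Theta$ consist of the two long simple roots. The space of conjugacy classes of $\Theta$-positive representations $\pi_1(S)\to G$ is homeomorphic to
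\[
\mathcal M_{K_S^4}(\widetilde G)\times H^0(K_S^2)\times H^0(K_S^6),
\]
where $\widetilde G$ has Lie algebra $\mathfrak{sl}_3(\R)$, $\mathfrak{sl}_3(\CC)$, $\mathfrak{su}^*(6)$ or $\mathfrak e_{6(-26)}$, respectively.
\end{cor}

Since $0\notin f+V$, we also get a statement on harmonic maps.

\begin{cor}
For every $\Theta$-positive representation and every complex structure on $S$, the differential of the equivariant harmonic map vanishes nowhere. In particular, equivariant minimal surfaces in $X$ have no branch points.
\end{cor}

\begin{oss}
Theorem \ref{thm:structure} involves no discrete group. It gives an invariant Cayley structure for every representation of a Fuchsian group that admits an equivariant positive quasi-circle. The group may have torsion, and need not be cocompact or finitely generated.
\end{oss}

\begin{thebibliography}{99}

\bibitem{ABCGGO} M. Aparicio-Arroyo, S. Bradlow, B. Collier, O. Garc\'ia-Prada, P. Gothen, A. Oliveira, \emph{$\mathrm{SO}(p,q)$-Higgs bundles and higher Teichm\"uller components}, Invent. Math. 218 (2019).

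\bibitem{BH} Y. Benoist, D. Hulin, \emph{Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017).

\bibitem{BGLPW} J. Beyrer, O. Guichard, F. Labourie, B. Pozzetti, A. Wienhard, \emph{Positivity, cross-ratios and the collar lemma}, arXiv:2409.06294.

\bibitem{BP} J. Beyrer, B. Pozzetti, \emph{Positive surface group representations in $\mathrm{PO}(p,q)$}, arXiv:2106.14725.

\bibitem{BGR} O. Biquard, O. Garc\'ia-Prada, R. Rubio, \emph{Higgs bundles, the Toledo invariant and the Cayley correspondence}, J. Topol. 10 (2017).

\bibitem{BCGGO} S. Bradlow, B. Collier, O. Garc\'ia-Prada, P. Gothen, A. Oliveira, \emph{A general Cayley correspondence and higher rank Teichm\"uller spaces}, Ann. of Math. 200 (2024).

\bibitem{BIW} M. Burger, A. Iozzi, A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010).

\bibitem{Cheng} S.-Y. Cheng, \emph{Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. 36 (1980).

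\bibitem{Cor} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem{FK} J. Faraut, A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem{FJ} M. Flensted-Jensen, \emph{Spherical functions on a real semisimple Lie group. A method of reduction to the complex case}, J. Funct. Anal. 30 (1978).

\bibitem{FG} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem{GG} W. L. Gan, V. Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).

\bibitem{Gui} O. Guichard, \emph{Composantes de Hitchin et repr\'esentations hyperconvexes de groupes de surface}, J. Differential Geom. 80 (2008).

\bibitem{GLW} O. Guichard, F. Labourie, A. Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.

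\bibitem{GW} O. Guichard, A. Wienhard, \emph{Generalizing Lusztig's total positivity}, Invent. Math. 239 (2025).

\bibitem{Hit} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

\bibitem{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem{LT} F. Labourie, J. Toulisse, \emph{Quasicircles and quasiperiodic surfaces in pseudo-hyperbolic spaces}, arXiv:2010.05704.

\bibitem{Li} Q. Li, \emph{Harmonic maps for Hitchin representations}, Geom. Funct. Anal. 29 (2019).

\bibitem{LM} Q. Li, T. Mochizuki, \emph{Higgs bundles in the Hitchin section over non-compact hyperbolic surfaces}, arXiv:2307.03365.

\bibitem{RS} J. M. Riestenberg, P. Smillie, \emph{Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space}, arXiv:2511.11469.

\bibitem{SY} R. Schoen, S.-T. Yau, \emph{Lectures on harmonic maps}, International Press, 1997.

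\bibitem{Tam} A. Tamburelli, \emph{Constant mean curvature foliation of domains of dependence in $AdS_3$}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{Yau} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975).

\end{thebibliography}

\end{document}
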